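\documentclass[oneside,11pt]{amsart}
\usepackage{amssymb}

\title[Convex sets of weights and exceptional collections]
{Convex sets of weights and exceptional collections on homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Oo}{\mathcal O}
\newcommand{\Uu}{\mathcal U}
\newcommand{\Ee}{\mathcal E}
\newcommand{\Ll}{\mathcal L}
\newcommand{\bG}{{\bf G}}
\newcommand{\bB}{{\bf B}}
\newcommand{\bP}{{\bf P}}
\newcommand{\bk}{{\bf k}}
\newcommand{\sA}{{\sf A}}
\newcommand{\sD}{{\sf D}}
\newcommand{\Rr}{\mathbb R}
\newcommand{\Zz}{\mathbb Z}
\newcommand{\Db}{{\rm D}^{b}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Conv}{Conv}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
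\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We prove that on any rational homogeneous space $\bG/\bP$ the homogeneous bundles with weights in a bounded convex Weyl-invariant set generate an admissible subcategory with a complete exceptional collection. More precisely, the Gram--Schmidt process, applied to the irreducible homogeneous bundles in the order of their distance from a suitable centre, returns at every step either zero or an exceptional object, and it ends with a complete exceptional collection on $\bG/\bP$. On flag varieties this gives a uniform substitute for an exceptional collection of line bundles, which need not exist. The proof is the same in all types.
\end{abstract}

\maketitle

\section{Introduction}

The first complete exceptional collections were found by A.~Beilinson on projective spaces (\cite{Be}) and by M.~Kapranov on grassmannians and quadrics (\cite{Kap}). They consist of irreducible homogeneous bundles, that is, of direct images $\Uu^{\lambda}$ of line bundles $\Ll_{\lambda}$ on the flag variety. In \cite{Sam} A.~Samokhin used such direct images to describe the derived category of the isotropic grassmannian ${\rm IGr}_{2,6}$, and suggested that the method should apply more widely. The same paper records the conjecture that every flag variety $\bG/\bB$ has a complete exceptional collection of line bundles, and asks for a uniform construction.

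Taken literally, these hopes were disappointed. The flag variety of type ${\bf G}_2$ has no complete exceptional collection of line bundles (\cite{AAGZ}). Irreducible bundles are seldom exceptional, and on the lagrangian grassmannians of rank at least five they do not suffice for a complete exceptional collection (\cite{KP}, Section 1.3). A.~Kuznetsov and A.~Polishchuk found special sets of weights, the exceptional blocks, for which the bundles $\Uu^{\lambda}$ nevertheless generate a subcategory with an exceptional collection. For classical groups their blocks yield collections of the expected length. The existence of complete exceptional collections on all $\bG/\bP$ was finally proved by A.~Samokhin and W.~van der Kallen in \cite{SvdK} and extended to twisted families in \cite{AS}. Their decompositions follow the Bruhat order. They are built from Joseph modules and relative Schubert modules, and rely on the theory of excellent filtrations.

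In this paper we show that the irreducible bundles do lead to a complete exceptional collection on every $\bG/\bP$, by the most naive procedure available. List all the $\Uu^{\lambda}$ by increasing distance from $\lambda$ to a fixed generic point $c$, and mutate each one through its predecessors. For $\bP\neq\bB$ the point $c$ must satisfy an explicit inequality at each simple root of the Levi subgroup. Theorem \ref{th:main} says that \emph{every object so obtained is either zero or exceptional, and the non-zero ones form a complete exceptional collection.} It also tells which weights survive.

It follows that there are many admissible subcategories generated by irreducible bundles. By Theorem \ref{th:convex}, \emph{for every bounded convex set $K$ invariant under the Weyl group, the homogeneous bundles with weights in $c+K$ generate a subcategory with a complete exceptional collection.} Here $c$ need not be generic. For instance, one may take all irreducible bundles whose Casimir eigenvalue is at most a given number. As far as we know, admissibility of subcategories generated by irreducible bundles had been established only for special sets of weights, such as those coming from the blocks of \cite{KP}. For $\bG/\bB$ we obtain a form of the line bundle conjecture that holds in all types: there is an explicit sequence of line bundles whose initial segments generate the same subcategories as the initial segments of a complete exceptional collection (Corollary \ref{cor:line}).

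The proof takes a few pages and works in any characteristic. Apart from basic facts on induced modules, it uses only the cohomology of line bundles on $\mathbb P^1$. Section \ref{sec:criterion} contains a general criterion for the Gram--Schmidt process to produce exceptional objects. In Section \ref{sec:flags} we verify it by letting the centre $c$ move: a suitably twisted Demazure functor reflects the centre in a neighbouring affine wall, and sends each costandard object either to a costandard object or to zero. The main theorems are proved in Section \ref{sec:main}, and Section \ref{sec:examples} gives examples.

Several ideas are borrowed. The use of two families of objects with the same leading terms and a triangular pairing on the Steinberg weights is due to \cite{SvdK}, where the centre is in effect infinitesimally close to the origin. The ordering of the weights of a Borel subgroup by length goes back to \cite{vdK}, and standard and costandard objects were defined by mutating line bundles in \cite{Bez}. Lemma \ref{lem:generation} adapts the argument of \cite{An} for Steinberg's theorem \cite{St}. Convex windows with a real centre appear in \cite{SVdB} and \cite{HLS}, and the centre plays a role similar to the slope of a stable envelope (\cite{Ok}). We do not use the results of these papers.

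Our exceptional objects are equivariant complexes, and we do not claim that they are sheaves. In particular, the conjecture that every $\bG/\bP$ has a complete exceptional collection of vector bundles (\cite{KP}, Conjecture 1.1) is not settled here.

\section*{Notation}

The field $\bk$ is algebraically closed, of any characteristic. Let $\bG$ be a simply connected semisimple group and ${\bf T}\subset\bB$ a maximal torus and a Borel subgroup. As in \cite{Jan}, the roots of $\bB$ are negative. We denote by $\Lambda$ the weight lattice, by $W$ the Weyl group, by $\omega_{\alpha}$ the fundamental weight of a simple root $\alpha$, and by $\rho$ the sum of the fundamental weights. The space $\Lambda_{\Rr}=\Lambda\otimes\Rr$ carries a $W$-invariant euclidean norm, and $Q_{+}\subset\Lambda_{\Rr}$ is the real cone spanned by the positive roots.

Let $\bP\supset\bB$ be the parabolic subgroup attached to a set $I$ of simple roots, and $W_I$ the Weyl group of its Levi subgroup. Put
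$$
\Lambda_I=\{\lambda\in\Lambda\colon\langle\lambda,\alpha^{\vee}\rangle\geq0\text{ for all }\alpha\in I\}.
$$
We write $Y=\bG/\bB$ and $X=\bG/\bP$, and $\pi\colon Y\to X$ is the projection. For $I=\{\alpha\}$ this projection is denoted $\pi_{\alpha}$.

All functors are derived, and $\Hom^{\bullet}(A,B)=\bigoplus_i\Hom(A,B[i])$. The subcategory generated by a set of objects is the smallest strictly full triangulated subcategory containing them. No direct summands are added.

\section{Preliminaries}

Let $\sD$ be a $\bk$-linear triangulated category in which all spaces $\Hom^{\bullet}(A,B)$ are finite-dimensional. A sequence $(E_1,\dots,E_n)$ is an \emph{exceptional collection} if $\Hom^{\bullet}(E_i,E_i)=\bk$ and $\Hom^{\bullet}(E_j,E_i)=0$ for $i<j$. It is \emph{complete} if it generates $\sD$. The subcategory $\sA$ generated by an exceptional collection is admissible (\cite{Bo}, Theorem 3.2). Thus every object $M$ fits into a triangle
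\begin{equation}\label{eq:mutation}
R_{\sA}M\longrightarrow M\longrightarrow M',\qquad M'\in\sA,\quad\Hom^{\bullet}(R_{\sA}M,\sA)=0,
\end{equation}
unique up to isomorphism. We call $R_{\sA}M$ the \emph{right mutation} of $M$ through $\sA$. For a single exceptional object $E$ one has $M'=\Hom^{\bullet}(M,E)^{\ast}\otimes E$, and in general $R_{\sA}=R_{E_n}\circ\dots\circ R_{E_1}$. This is the categorical form of a step of the Gram--Schmidt process. Left mutations are defined dually.

We turn to weights. For $x\in\Lambda_{\Rr}$ put $C(x)=\Conv(Wx)$. If $\xi$ is dominant, then $x\in C(\xi)$ if and only if $\xi-wx\in Q_{+}$ for all $w\in W$. Hence
\begin{equation}\label{eq:sum}
C(\xi)+C(\eta)\subset C(\xi+\eta)\qquad\text{for dominant }\xi,\eta.
\end{equation}
The same holds for convex hulls of $W_I$-orbits of vectors dominant with respect to $I$. Recall also that dominant vectors lie in $Q_{+}$, and that $0\in C(x)$ for all $x$.

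\begin{definition}
A point $c\in\Lambda_{\Rr}$ is \emph{generic} if $c-wc\notin\Lambda$ for all $w\neq1$. It is \emph{adapted to} $\bP$ if it is generic and
$$
-1<\langle c,\alpha^{\vee}\rangle<0\qquad\text{for all }\alpha\in I.
$$
For generic $c$ and $\nu,\lambda\in\Lambda$ we write $\nu\preceq_c\lambda$ if $\nu-c\in C(\lambda-c)$.
\end{definition}

Generic points are dense. Taking for $w$ a reflection, one sees that $\langle c,\beta^{\vee}\rangle\notin\Zz$ for a generic $c$ and every root $\beta$.

If $\nu\preceq_c\lambda$, then $|\nu-c|\leq|\lambda-c|$. In case of equality $\nu-c=w(\lambda-c)$ for some $w$, so $w=1$ and $\nu=\lambda$. Therefore $\preceq_c$ is a partial order, every weight has finitely many predecessors, and
\begin{equation}\label{eq:norm}
\nu\prec_c\lambda\quad\Longrightarrow\quad|\nu-c|<|\lambda-c|.
\end{equation}
Let $g$ be an affine transformation in $\Lambda\rtimes W$, or $g=-1$. Then $gc$ is generic, and $\nu\preceq_c\lambda$ is equivalent to $g\nu\preceq_{gc}g\lambda$. A \emph{lower set} in a partially ordered set is a subset that contains the predecessors of its elements.

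\begin{definition}
Let $\Pi$ be the open box $\{x\colon0<\langle x,\alpha^{\vee}\rangle<1\text{ for all simple }\alpha\}$. For generic $c$ put
$$
\Sigma_c=\{\lambda\in\Lambda\colon\lambda-c\in W\Pi\},\qquad
\ell_c(\lambda)=\#\{\beta>0\colon\langle\lambda-c,\beta^{\vee}\rangle<0\}.
$$
\end{definition}

For each $w\in W$ the box $w^{-1}c+\Pi$ contains exactly one weight. So there is exactly one $\lambda\in\Sigma_c$ with $\lambda-c$ in a given Weyl chamber. If $c$ is adapted to $\bP$, then $\lambda\in\Lambda_I$ if and only if $\langle\lambda-c,\alpha^{\vee}\rangle>0$ for all $\alpha\in I$. Thus $\Sigma_c\cap\Lambda_I$ has $|W|/|W_I|$ elements. For $c=-\varepsilon\rho$ with small $\varepsilon>0$, the set $\Sigma_c$ consists of the Steinberg weights $w(\sum_{w\alpha<0}\omega_{\alpha})$ of \cite{St}.

Finally, we recall some facts on homogeneous bundles. Let $\Db_{\bG}(Y)$ be the bounded derived category of equivariant coherent sheaves on $Y$, that is, of finite-dimensional $\bB$-modules, and define $\Db_{\bG}(X)$ similarly. Morphisms in these categories are denoted $\Hom_{\bG}$. We write $\Hom_Y$ and $\Hom_X$ for morphisms after forgetting the equivariant structure. Forgetting commutes with inverse and direct images, tensor products and duals.

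For $M\in\Db_{\bG}(Y)$ and $\mu\in\Lambda$, let $M_{\mu}$ be the $\mu$-weight space of the corresponding complex of $\bB$-modules. This is an exact functor to complexes of vector spaces. We call $\mu$ a \emph{weight} of $M$ if $M_{\mu}$ is not acyclic. The objects with weights in a given set form the subcategory generated by the line bundles $\Ll_{\mu}$ with $\mu$ in this set. We need three standard facts.

\begin{itemize}
\item[(B1)] The space $\Hom^{\bullet}_{\bG}(\Ll_{\nu},\Ll_{\mu})$ is finite-dimensional. It vanishes unless $\nu-\mu\in Q_{+}$, and equals $\bk$ for $\nu=\mu$ (\cite{Jan}, II.4.10). So any finite set of line bundles can be ordered into an exceptional collection in the \emph{equivariant} category.

\item[(B2)] For $\lambda\in\Lambda_I$ the object $\Uu^{\lambda}=\pi_{\ast}\Ll_{\lambda}$ is a vector bundle, and $\Uu^{0}=\Oo_X$. The weights of $\pi^{\ast}\Uu^{\lambda}$ lie in $\Conv(W_I\lambda)$, and the counit $\pi^{\ast}\Uu^{\lambda}\to\Ll_{\lambda}$ is an isomorphism on $\lambda$-weight spaces (\cite{Jan}, II.2.2, II.2.6 and II.4.5, applied to the Levi subgroup). In characteristic zero the $\Uu^{\lambda}$ are precisely the irreducible homogeneous bundles on $X$.

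\item[(B3)] Let $n=\langle\nu,\alpha^{\vee}\rangle$. For $n\geq0$ the object $\pi_{\alpha}^{\ast}\pi_{\alpha\ast}\Ll_{\nu}$ is a bundle with weights $\nu,\nu-\alpha,\dots,\nu-n\alpha$, each occurring once. For $n=-1$ it is zero. For $n\leq-2$ its weights are $\nu+\alpha,\dots,\nu+(|n|-1)\alpha$ (\cite{Jan}, II.5.2).
\end{itemize}

\section{A theorem on orthogonalization}\label{sec:criterion}

Let $\sD$ be as at the beginning of the previous section. Let $(S,\preceq)$ be a partially ordered set in which every element has finitely many predecessors, and let $U_{\lambda}$, $\lambda\in S$, be objects of $\sD$. For $\Omega\subset S$ denote by $\sA_{\Omega}$ the subcategory generated by the $U_{\nu}$ with $\nu\in\Omega$. We write $\sA_{\prec\lambda}$ when $\Omega=\{\nu\colon\nu\prec\lambda\}$.

\begin{theorem}\label{th:criterion}
Suppose given a subset $\Sigma\subset S$ and a function $\ell\colon\Sigma\to\Zz$ such that:
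\begin{itemize}
\item[(i)] For $\lambda\notin\Sigma$ one has $U_{\lambda}\in\sA_{\prec\lambda}$.
\item[(ii)] For $\lambda\in\Sigma$ there are morphisms $\Delta_{\lambda}\to U_{\lambda}\to\nabla_{\lambda}$, both with cones in $\sA_{\prec\lambda}$.
\item[(iii)] For $\nu,\lambda\in\Sigma$ with $\ell(\nu)\leq\ell(\lambda)$, the space $\Hom^{\bullet}(\Delta_{\nu},\nabla_{\lambda})$ is $\bk$ if $\nu=\lambda$ and zero otherwise.
\end{itemize}
Then for every finite lower set $\Omega\subset S$ the category $\sA_{\Omega}$ is generated by an exceptional collection of length $|\Omega\cap\Sigma|$. If $\lambda$ is a minimal element of $S\setminus\Omega$, then $R_{\sA_{\Omega}}U_{\lambda}$ is exceptional for $\lambda\in\Sigma$ and zero for $\lambda\notin\Sigma$.
\end{theorem}

\begin{proof}
The two assertions for $\Omega$ imply the first one for $\Omega\cup\{\lambda\}$. By induction on $|\Omega|$, it is therefore enough to deduce the second assertion from the first. All predecessors of $\lambda$ lie in $\Omega$, so the case $\lambda\notin\Sigma$ follows from (i).

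Let $\lambda\in\Sigma$. Consider the following subcategories of $\sA_{\Omega}$:
\begin{align*}
\sA^{-}&=\langle\Delta_{\nu}\colon\nu\in\Omega\cap\Sigma,\ \ell(\nu)\leq\ell(\lambda)\rangle,\\
\sA^{+}&=\langle\nabla_{\nu}\colon\nu\in\Omega\cap\Sigma,\ \ell(\nu)>\ell(\lambda)\rangle.
\end{align*}
Together they generate $\sA_{\Omega}$. Indeed, let $\nu\in\Omega$. If the category that they generate contains $\sA_{\prec\nu}$, then it contains $U_{\nu}$ by (i) or (ii), and one concludes by induction on $\nu$. By (iii),
\begin{equation}\label{eq:three}
\Hom^{\bullet}(\sA^{-},\sA^{+})=0,\qquad\Hom^{\bullet}(\Delta_{\lambda},\sA^{+})=0,\qquad\Hom^{\bullet}(\sA^{-},\nabla_{\lambda})=0.
\end{equation}
The first equality shows that $\sA_{\Omega}=\langle\sA^{+},\sA^{-}\rangle$ is a semiorthogonal decomposition. In particular, $\sA^{-}$ is the left orthogonal of $\sA^{+}$ in $\sA_{\Omega}$.

Put $E=R_{\sA_{\Omega}}U_{\lambda}$. By (ii), $E$ is also the right mutation of $\Delta_{\lambda}$ and of $\nabla_{\lambda}$. Consider the triangle (\ref{eq:mutation}) for $\Delta_{\lambda}$:
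$$
E\longrightarrow\Delta_{\lambda}\longrightarrow A,\qquad A\in\sA_{\Omega}.
$$
Both $E$ and $\Delta_{\lambda}$ are left orthogonal to $\sA^{+}$. Hence so is $A$, and $A\in\sA^{-}$. By (\ref{eq:three}) we get $\Hom^{\bullet}(A,\nabla_{\lambda})=0$. Since the cone of $E\to\nabla_{\lambda}$ lies in $\sA_{\Omega}$, it follows that
$$
\Hom^{\bullet}(E,E)=\Hom^{\bullet}(E,\nabla_{\lambda})=\Hom^{\bullet}(\Delta_{\lambda},\nabla_{\lambda})=\bk.
$$
Thus $E$ is exceptional.
\end{proof}

\section{Standard and costandard objects on flag varieties}\label{sec:flags}

Let $c$ be generic. Denote by $\sD^{c}_{\preceq\lambda}$ and $\sD^{c}_{\prec\lambda}$ the subcategories of $\Db_{\bG}(Y)$ formed by the objects all of whose weights are $\preceq_c\lambda$ and $\prec_c\lambda$, respectively.

By (B1), the line bundles $\Ll_{\nu}$ with $\nu\preceq_c\lambda$ can be ordered into a complete exceptional collection in $\sD^{c}_{\preceq\lambda}$. Mutating $\Ll_{\lambda}$ to the left end of this collection, we obtain a morphism
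$$
\Ll_{\lambda}\longrightarrow\nabla^{c}_{\lambda}
$$
with cone in $\sD^{c}_{\prec\lambda}$. The \emph{costandard object} $\nabla^{c}_{\lambda}$ is exceptional in the equivariant category and generates the right orthogonal of $\sD^{c}_{\prec\lambda}$ in $\sD^{c}_{\preceq\lambda}$. Its $\lambda$-weight space is $\bk$. Consequently,
\begin{equation}\label{eq:recognition}
M\in\sD^{c}_{\preceq\lambda},\quad\Hom^{\bullet}_{\bG}(\sD^{c}_{\prec\lambda},M)=0
\qquad\Longrightarrow\qquad M\simeq M_{\lambda}\otimes\nabla^{c}_{\lambda}.
\end{equation}
The \emph{standard object} is $\Delta^{c}_{\lambda}=(\nabla^{-c}_{-\lambda})^{\vee}$. It has a morphism to $\Ll_{\lambda}$ with cone in $\sD^{c}_{\prec\lambda}$, and $\Hom^{\bullet}_{\bG}(\Delta^{c}_{\lambda},\sD^{c}_{\prec\lambda})=0$. Tensoring either object with $\Ll_{\mu}$ replaces $(c,\lambda)$ by $(c+\mu,\lambda+\mu)$.

We now move the centre. For a simple root $\alpha$ and $m\in\Zz$ consider the twisted Demazure functor
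$$
F_{\alpha,m}(M)=\Ll_{m\omega_{\alpha}}\otimes\pi_{\alpha}^{\ast}\pi_{\alpha\ast}(M\otimes\Ll_{-m\omega_{\alpha}}).
$$
The left adjoint of $\pi_{\alpha}^{\ast}$ is $M\mapsto(\pi_{\alpha\ast}(M^{\vee}))^{\vee}$. Hence the left adjoint of $F_{\alpha,m}$ is
\begin{equation}\label{eq:adjoint}
F'_{\alpha,m}(M)=(F_{\alpha,-m}(M^{\vee}))^{\vee},
\end{equation}
both on $\Db_{\bG}(Y)$ and on $\Db(Y)$.

Given $c$ and $\alpha$, write $\langle c,\alpha^{\vee}\rangle=m+f$ with $m\in\Zz$ and $0<f<1$, and put
\begin{equation}\label{eq:data}
s(x)=x-(\langle x,\alpha^{\vee}\rangle-m)\alpha,\qquad c'=s(c),\qquad F=F_{\alpha,m},\qquad F'=F'_{\alpha,m}.
\end{equation}
Thus $s$ is the reflection in the nearest affine wall of $\alpha$ below $c$. It interchanges the orders $\preceq_c$ and $\preceq_{c'}$, and $s\nu-c=s_{\alpha}(\nu-c')$, where $s_{\alpha}\in W$ is the simple reflection.

There is a symmetry in these data. Since $\langle-c',\alpha^{\vee}\rangle=-m+f$, the functor attached to the pair $(-c',\alpha)$ is $F_{\alpha,-m}$, the reflection is $x\mapsto-s(-x)$, and the reflected centre is $-c$. So by (\ref{eq:adjoint}), a statement on $F$ that holds for all generic centres gives a dual statement on $F'$.

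\begin{lemma}\label{lem:weights}
Let $\nu\in\Lambda$. All weights of $F\Ll_{\nu}$ are $\preceq_c s\nu$. The weight space $(F\Ll_{\nu})_{s\nu}$ is $\bk$ if $\langle\nu-c',\alpha^{\vee}\rangle>0$, and zero otherwise. All weights of $F'\Ll_{\nu}$ are $\preceq_{c'}s\nu$.
\end{lemma}

\begin{proof}
Put $n=\langle\nu,\alpha^{\vee}\rangle-m$. Then $s\nu=\nu-n\alpha$ and $\langle\nu-c',\alpha^{\vee}\rangle=n+f$. The latter number is positive exactly when $n\geq0$, so the assertion on the weight space follows from (B3).

The polytope $C(s\nu-c)$ contains the segment joining $s\nu-c$ to its mirror image $\nu-c'$. This segment consists of the points $y$ of the line $\nu-c+\Rr\alpha$ that satisfy
$$
|\langle y,\alpha^{\vee}\rangle|\leq|n+f|.
$$
Let $\mu$ be a weight of $F\Ll_{\nu}$, and put $x=\langle\mu,\alpha^{\vee}\rangle-m$. The point $\mu-c$ lies on this line, and $\langle\mu-c,\alpha^{\vee}\rangle=x-f$. We apply (B3) again. If $n\geq0$, then $|x|\leq n$ and $|x-f|\leq n+f$. If $n\leq-2$, then $|x|\leq|n|-2$ and
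$$
|x-f|\leq|n|-2+f<|n|-f=|n+f|.
$$
In both cases $\mu\preceq_c s\nu$. The assertion on $F'$ is the dual one.
\end{proof}

\begin{proposition}\label{prop:reflection}
For every $\nu\in\Lambda$ one has
$$
F\nabla^{c'}_{\nu}\simeq
\begin{cases}\nabla^{c}_{s\nu}&\text{if }\langle\nu-c',\alpha^{\vee}\rangle>0,\\0&\text{otherwise,}\end{cases}
\qquad
F'\Delta^{c}_{\nu}\simeq
\begin{cases}\Delta^{c'}_{s\nu}&\text{if }\langle\nu-c,\alpha^{\vee}\rangle<0,\\0&\text{otherwise.}\end{cases}
$$
\end{proposition}

\begin{proof}
Put $M=F\nabla^{c'}_{\nu}$. By Lemma \ref{lem:weights}, the functor $F$ sends $\sD^{c'}_{\preceq\nu}$ to $\sD^{c}_{\preceq s\nu}$ and $\sD^{c'}_{\prec\nu}$ to $\sD^{c}_{\prec s\nu}$. Hence $M\in\sD^{c}_{\preceq s\nu}$ and $M_{s\nu}\simeq(F\Ll_{\nu})_{s\nu}$.

If $\mu\prec_c s\nu$, then $F'\Ll_{\mu}\in\sD^{c'}_{\prec\nu}$ by the same lemma, and so
$$
\Hom^{\bullet}_{\bG}(\Ll_{\mu},M)=\Hom^{\bullet}_{\bG}(F'\Ll_{\mu},\nabla^{c'}_{\nu})=0.
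$$
Now (\ref{eq:recognition}) gives $M\simeq(F\Ll_{\nu})_{s\nu}\otimes\nabla^{c}_{s\nu}$. This is the first formula, and the second is dual to it.
\end{proof}

In particular,
\begin{equation}\label{eq:descent}
\nabla^{c}_{\lambda}\simeq F\nabla^{c'}_{s\lambda}\qquad\text{whenever }\langle\lambda-c,\alpha^{\vee}\rangle<0.
\end{equation}
We use this to control direct images to $X$.

\begin{proposition}\label{prop:push}
Let $c$ be adapted to $\bP$.
\begin{itemize}
\item[(a)] For $\nu\in\Lambda$ the object $\pi_{\ast}\Ll_{\nu}$ lies in the subcategory of $\Db_{\bG}(X)$ generated by the $\Uu^{\mu}$ with $\mu\in\Lambda_I$ and $\mu\preceq_c\nu$.
\item[(b)] For $\lambda\in\Lambda_I$ the cone of the counit $\pi^{\ast}\Uu^{\lambda}\to\Ll_{\lambda}$ lies in $\sD^{c}_{\prec\lambda}$.
\item[(c)] For $\lambda\in\Lambda_I$ the counit $\pi^{\ast}\pi_{\ast}\Delta^{c}_{\lambda}\to\Delta^{c}_{\lambda}$ is an isomorphism.
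\end{itemize}
\end{proposition}

\begin{proof}
(a) We argue by induction on $\nu$. The case $\nu\in\Lambda_I$ is trivial. Otherwise choose $\alpha\in I$ with $\langle\nu,\alpha^{\vee}\rangle\leq-1$. Then $\langle\nu-c,\alpha^{\vee}\rangle<0$, and $m=-1$ in (\ref{eq:data}). By (\ref{eq:descent}), the object $\nabla^{c}_{\nu}$ has the form $\Ll_{-\omega_{\alpha}}\otimes\pi_{\alpha}^{\ast}N$. It is therefore annihilated by $\pi_{\alpha\ast}$, and hence by $\pi_{\ast}$. So $\pi_{\ast}\Ll_{\nu}$ is the direct image of an object of $\sD^{c}_{\prec\nu}$, and the induction hypothesis applies.

(b) Both $\lambda$ and $-c$ are dominant with respect to $I$. By (B2) and the analogue of (\ref{eq:sum}) for $W_I$, a weight $\mu$ of $\pi^{\ast}\Uu^{\lambda}$ satisfies
$$
\mu-c\in\Conv(W_I\lambda)+\Conv(W_I(-c))\subset\Conv(W_I(\lambda-c))\subset C(\lambda-c).
$$
Thus $\mu\preceq_c\lambda$. The weight $\lambda$ itself does not occur in the cone, by (B2).

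(c) By (a) and (b), the functor $\pi^{\ast}\pi_{\ast}$ preserves $\sD^{c}_{\prec\lambda}$. Let $\mu$ be a weight with $\mu\not\prec_c\lambda$. The morphism $\Delta^{c}_{\lambda}\to\Ll_{\lambda}$, its image under $\pi^{\ast}\pi_{\ast}$, and the counit for $\Ll_{\lambda}$ are all isomorphisms on $\mu$-weight spaces. By naturality, so is the counit for $\Delta^{c}_{\lambda}$. Hence its cone $N$ lies in $\sD^{c}_{\prec\lambda}$.

Since $\Hom_{\bG}(\Delta^{c}_{\lambda},N)=0$, the object $\Delta^{c}_{\lambda}$ is a direct summand of $\pi^{\ast}\pi_{\ast}\Delta^{c}_{\lambda}$. As $\pi_{\ast}\Oo_Y=\Oo_X$, the counit is an isomorphism on all inverse images from $X$, and hence on their direct summands.
\end{proof}

The next statement concerns morphisms in the \emph{non-equivariant} category.

\begin{proposition}\label{prop:pairing}
Let $c$ be generic, and let $\nu,\lambda\in\Sigma_c$ satisfy $\ell_c(\nu)\leq\ell_c(\lambda)$. Then
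$$
\Hom^{\bullet}_{Y}(\Delta^{c}_{\nu},\nabla^{c}_{\lambda})=
\begin{cases}\bk&\text{if }\nu=\lambda,\\0&\text{otherwise.}\end{cases}
$$
\end{proposition}

\begin{proof}
We use induction on $\ell_c(\lambda)$, for all generic $c$ at once.

Suppose that $\ell_c(\lambda)=0$. Then both $\lambda-c$ and $\nu-c$ lie in $\Pi$, so $\nu=\lambda$. After tensoring with $\Ll_{-\lambda}$ we may assume that $\lambda=0$. Then $-c\in\Pi$, which means that $c$ is adapted to the parabolic subgroup $\bG$ itself. Since $-c$ is dominant, every $\mu\prec_c0$ lies in $-Q_{+}\setminus\{0\}$. By (B1) and (\ref{eq:recognition}) it follows that $\nabla^{c}_{0}\simeq\Oo_Y$. No such $\mu$ is dominant, so ${\rm H}^{\bullet}(Y,\Ll_{\mu})=0$ for all $\mu\prec_c0$ by Proposition \ref{prop:push}(a). Thus ${\rm H}^{\bullet}(Y,\Delta^{c}_{0})=\bk$, and $\Delta^{c}_{0}\simeq\Oo_Y$ by Proposition \ref{prop:push}(c). The assertion now reads ${\rm H}^{\bullet}(Y,\Oo_Y)=\bk$.

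Suppose that $\ell_c(\lambda)>0$. Choose a simple root $\alpha$ with $\langle\lambda-c,\alpha^{\vee}\rangle<0$. By (\ref{eq:descent}) and adjunction,
$$
\Hom^{\bullet}_{Y}(\Delta^{c}_{\nu},\nabla^{c}_{\lambda})=\Hom^{\bullet}_{Y}(F'\Delta^{c}_{\nu},\nabla^{c'}_{s\lambda}).
$$
If $\langle\nu-c,\alpha^{\vee}\rangle>0$, then $\nu\neq\lambda$, and the right-hand side vanishes by Proposition \ref{prop:reflection}. Otherwise it equals $\Hom^{\bullet}_{Y}(\Delta^{c'}_{s\nu},\nabla^{c'}_{s\lambda})$. The vectors $s\nu-c'$ and $s\lambda-c'$ are obtained from $\nu-c$ and $\lambda-c$ by applying $s_{\alpha}$. Hence $s\nu,s\lambda\in\Sigma_{c'}$, and
$$
\ell_{c'}(s\nu)=\ell_c(\nu)-1\leq\ell_c(\lambda)-1=\ell_{c'}(s\lambda).
$$
The induction hypothesis for the centre $c'$ concludes the proof.
\end{proof}

It remains to dispose of the weights outside $\Sigma_c$.

\begin{lemma}\label{lem:generation}
If $\lambda\notin\Sigma_c$, then $\Ll_{\lambda}$ lies in the subcategory of $\Db(Y)$ generated by the $\Ll_{\nu}$ with $\nu\prec_c\lambda$.
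\end{lemma}

\begin{proof}
Write $\lambda-c=w\xi$ with $\xi$ dominant. Since $c$ is generic and $\xi\notin\Pi$, there is a simple root $\alpha$ with $\langle\xi,\alpha^{\vee}\rangle>1$. The vector $\xi-\omega_{\alpha}$ is dominant. Put $\mu=\lambda-w\omega_{\alpha}$. By (\ref{eq:sum}),
$$
\mu-c+C(\omega_{\alpha})\subset C(\xi-\omega_{\alpha})+C(\omega_{\alpha})\subset C(\lambda-c).
$$
In particular $\mu\prec_c\lambda$, because $0\in C(\omega_{\alpha})$.

The $\bG$-module $V={\rm H}^{0}(Y,\Ll_{\omega_{\alpha}})$ has weights in $C(\omega_{\alpha})$, and the weight $w\omega_{\alpha}$ occurs in it once. So the bundle $V\otimes\Ll_{\mu}$ has a filtration in which one factor is $\Ll_{\lambda}$ and all the others are line bundles $\Ll_{\nu}$ with $\nu\prec_c\lambda$. Once the equivariant structure is forgotten, this bundle is a direct sum of copies of $\Ll_{\mu}$. The lemma follows.
\end{proof}

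\section{Complete exceptional collections on homogeneous spaces}\label{sec:main}

Let $c$ be adapted to $\bP$. An enumeration $\lambda_1,\lambda_2,\dots$ of $\Lambda_I$ is called \emph{compatible with} $c$ if $\lambda_i\prec_c\lambda_j$ implies $i<j$. By (\ref{eq:norm}), any enumeration in which $|\lambda_n-c|$ does not decrease is compatible.

\begin{theorem}\label{th:main}
Let $X=\bG/\bP$, let $c$ be adapted to $\bP$, and let $\lambda_1,\lambda_2,\dots$ be an enumeration of $\Lambda_I$ compatible with $c$. Denote by $\sA_n\subset\Db(X)$ the subcategory generated by $\Uu^{\lambda_1},\dots,\Uu^{\lambda_n}$. Then:
\begin{itemize}
\item[(i)] Every $\sA_n$ is admissible.
\item[(ii)] The object $E_n=R_{\sA_{n-1}}\Uu^{\lambda_n}$ is exceptional if $\lambda_n\in\Sigma_c$, and is zero otherwise.
\item[(iii)] The non-zero objects among $E_1,\dots,E_n$ form an exceptional collection generating $\sA_n$. All the non-zero $E_n$ together form a complete exceptional collection in $\Db(X)$, of length $|W|/|W_I|$.
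\end{itemize}
\end{theorem}

\begin{proof}
We apply Theorem \ref{th:criterion} to $\sD=\Db(X)$, with
$$
S=(\Lambda_I,\preceq_c),\qquad\Sigma=\Sigma_c\cap\Lambda_I,\qquad\ell=\ell_c,
$$
$$
U_{\lambda}=\Uu^{\lambda},\qquad\Delta_{\lambda}=\pi_{\ast}\Delta^{c}_{\lambda},\qquad\nabla_{\lambda}=\pi_{\ast}\nabla^{c}_{\lambda}.
$$
By Proposition \ref{prop:push}(a), for $\lambda\in\Lambda_I$ and any weight $\nu\prec_c\lambda$ the object $\pi_{\ast}\Ll_{\nu}$ lies in $\sA_{\prec\lambda}$. Hence the first hypothesis of Theorem \ref{th:criterion} follows from Lemma \ref{lem:generation}. The second follows by applying $\pi_{\ast}$ to the morphisms $\Delta^{c}_{\lambda}\to\Ll_{\lambda}\to\nabla^{c}_{\lambda}$. For $\nu,\lambda\in\Sigma$, adjunction and Proposition \ref{prop:push}(c) give
$$
\Hom^{\bullet}_{X}(\pi_{\ast}\Delta^{c}_{\nu},\pi_{\ast}\nabla^{c}_{\lambda})
=\Hom^{\bullet}_{Y}(\pi^{\ast}\pi_{\ast}\Delta^{c}_{\nu},\nabla^{c}_{\lambda})
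=\Hom^{\bullet}_{Y}(\Delta^{c}_{\nu},\nabla^{c}_{\lambda}).
$$
So the third hypothesis is Proposition \ref{prop:pairing}.

The initial segments of the enumeration are finite lower sets, so this proves everything except completeness. The subcategory generated by the non-zero $E_n$ is admissible and contains every $\Uu^{\lambda}$. Among these are all powers of an ample line bundle on $X$. Its orthogonal is therefore zero, and it equals $\Db(X)$.
\end{proof}

In the next theorem the centre need not be generic, and no ordering has to be chosen. By the weights of a homogeneous bundle on $X$ we mean those of the corresponding $\bP$-module.

\begin{theorem}\label{th:convex}
Let $c\in\Lambda_{\Rr}$ satisfy $-1\leq\langle c,\alpha^{\vee}\rangle\leq0$ for all $\alpha\in I$, and let $K\subset\Lambda_{\Rr}$ be a bounded convex $W$-invariant set. Let $\sA(c+K)\subset\Db(X)$ be the subcategory generated by the homogeneous bundles all of whose weights lie in $c+K$. Then:
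\begin{itemize}
\item[(i)] $\sA(c+K)$ is generated by the $\Uu^{\lambda}$ with $\lambda\in\Lambda_I\cap(c+K)$.
\item[(ii)] $\sA(c+K)$ is generated by an initial segment of a complete exceptional collection in $\Db(X)$. In particular, it is admissible.
\item[(iii)] For a finite chain $K_1\subset\dots\subset K_r$ of such sets, one collection serves for all the $\sA(c+K_i)$.
\end{itemize}
\end{theorem}

\begin{proof}
Put $\Omega=\Lambda\cap(c+K)$. For $\lambda\in\Omega$ one has $C(\lambda-c)\subset K$. Since $\Omega$ is finite and $\Lambda$ is discrete, there is $\varepsilon>0$ such that the distance from $\nu-c$ to $C(\lambda-c)$ is at least $\varepsilon$ for all $\lambda\in\Omega$ and $\nu\in\Lambda\setminus\Omega$.

The inequalities on $c$ allow us to choose a point $c_1$ adapted to $\bP$ with $|c_1-c|<\varepsilon/2$. Every point of $C(\lambda-c_1)$ is at distance less than $\varepsilon/2$ from $C(\lambda-c)$. So $\nu-c_1\notin C(\lambda-c_1)$ for $\lambda$ and $\nu$ as above. In other words, $\Omega$ is a lower set for $\preceq_{c_1}$.

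By Proposition \ref{prop:push}(b), the bundle $\Uu^{\lambda}$ has weights in $\Omega$ whenever $\lambda\in\Omega\cap\Lambda_I$. Conversely, let $M$ be a homogeneous bundle with weights in $\Omega$. Then $M=\pi_{\ast}\pi^{\ast}M$ lies in the subcategory generated by these $\Uu^{\lambda}$, by Proposition \ref{prop:push}(a). This proves (i).

Enumerate first $\Omega\cap\Lambda_I$ and then its complement in $\Lambda_I$, each by non-decreasing distance from $c_1$. This enumeration is compatible with $c_1$, and (ii) follows from Theorem \ref{th:main}. For (iii), choose $c_1$ close enough to $c$ for all the $K_i$, and enumerate the successive differences in the same way.
\end{proof}

\begin{remark}
Two centres are available for every $\bP$. For $c=-\rho$ and $K$ a ball, the category $\sA(c+K)$ is generated by the $\Uu^{\lambda}$ whose Casimir eigenvalue $|\lambda+\rho|^{2}-|\rho|^{2}$ does not exceed a given bound. For $c=0$ the definition gives
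$$
\sA(K)\otimes\sA(K')\subset\sA(K+K'),\qquad\sA(K)^{\vee}=\sA(-K).
$$
So the balls centred at the origin define a filtration of $\Db(X)$ by admissible subcategories which is compatible with tensor products and is preserved by duality.
\end{remark}

For $\bP=\bB$ there is no restriction on the centre, and we obtain the following.

\begin{corollary}\label{cor:line}
On the flag variety of any semisimple group, the line bundles with weights in any translate of a bounded convex $W$-invariant set generate an admissible subcategory.

Let $c$ be generic, and list $\Sigma_c=\{\mu_1,\dots,\mu_{|W|}\}$ by non-decreasing distance from $c$. Then $\Db(\bG/\bB)$ has a complete exceptional collection $(E_1,\dots,E_{|W|})$ such that
$$
\langle E_1,\dots,E_n\rangle=\langle\Ll_{\mu_1},\dots,\Ll_{\mu_n}\rangle\qquad\text{for every }n.
$$
\end{corollary}

Return to the setting of Theorem \ref{th:main}. We discard the weights for which $E_n=0$ and renumber the others as $\mu_1,\dots,\mu_N$. The corresponding exceptional objects are now $E_1,\dots,E_N$. Their classes are given by the classical determinantal formula for orthogonal polynomials.

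\begin{corollary}\label{cor:det}
Put $g_{ij}=\chi(\Uu^{\mu_i},\Uu^{\mu_j})$. All leading principal minors of the matrix $(g_{ij})$ are equal to $1$, and in ${\rm K}^{0}(X)$ one has
$$
[E_n]=\det\begin{pmatrix}
g_{11}&\dots&g_{1,n-1}&[\Uu^{\mu_1}]\\
\vdots&&\vdots&\vdots\\
g_{n1}&\dots&g_{n,n-1}&[\Uu^{\mu_n}]
\end{pmatrix}.
$$
\end{corollary}

\begin{proof}
The classes $[E_i]$ and $[\Uu^{\mu_i}]$ differ by a unitriangular matrix, and the Gram matrix of the $E_i$ is unitriangular. This gives the first assertion. It follows that there is a unique class $v=[\Uu^{\mu_n}]+\sum_{i<n}a_i[\Uu^{\mu_i}]$ with $\chi(v,\Uu^{\mu_j})=0$ for all $j<n$. Both sides of the formula have these properties.
\end{proof}

The construction also works in families. We use Theorem 3.1 of \cite{Sam}: if $p\colon Z\to S$ is a flat proper morphism of smooth schemes in characteristic zero, and objects $\Ee_1,\dots,\Ee_N\in\Db(Z)$ restrict to a complete exceptional collection on every fibre, then the subcategories $p^{\ast}\Db(S)\otimes\Ee_i$ are equivalent to $\Db(S)$ and form a semiorthogonal decomposition of $\Db(Z)$.

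\begin{corollary}\label{cor:family}
Let $\bk$ have characteristic zero, let $\mathcal G$ be a principal $\bG$-bundle over a smooth variety $S$, and let $p\colon\mathcal G/\bP\to S$ be the associated fibration. There is a semiorthogonal decomposition
$$
\Db(\mathcal G/\bP)=\langle p^{\ast}\Db(S)\otimes\Ee_1,\dots,p^{\ast}\Db(S)\otimes\Ee_N\rangle
$$
whose first $n$ components generate, for every $n$, the same subcategory as the $p^{\ast}\Db(S)\otimes\Uu^{\mu_i}_{\mathcal G}$ with $i\leq n$. Here $\Uu^{\mu}_{\mathcal G}$ is the bundle associated with $\Uu^{\mu}$.
\end{corollary}

\begin{proof}
For $M,E\in\Db_{\bG}(X)$ the complex $\Hom^{\bullet}_X(M,E)$ is a complex of $\bG$-modules, and the morphism $M\to\Hom^{\bullet}_X(M,E)^{\ast}\otimes E$ is equivariant. So, inductively, $E_n$ lifts to $\Db_{\bG}(X)$. It differs there from $\Uu^{\mu_n}$ by an iterated extension of objects $V\otimes E_i$, with $i<n$ and $V$ a complex of $\bG$-modules.

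Let $\Ee_n$ be the associated object on $\mathcal G/\bP$. The theorem just quoted gives the decomposition. The object associated with $V$ is an inverse image from $S$, which gives the last assertion.
\end{proof}

Decompositions of such fibrations into copies of $\Db(S)$ were constructed in \cite{AS}. What Corollary \ref{cor:family} adds is a decomposition whose filtration is generated by irreducible bundles.

\section{Homogeneous spaces of groups of rank two}\label{sec:examples}

In this section $\bk$ has characteristic zero and $\varepsilon>0$ is small. The examples show that the bundles $\Uu^{\mu_i}$ need not form an exceptional collection in any order, that they need not be exceptional, and that some restriction on the centre is necessary.

Let $\bG={\bf SL}_3$, $\bP=\bB$ and $c=-\varepsilon\rho$. In the basis of fundamental weights, the set $\Sigma_c$, listed by distance from $c$, is
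$$
(0,0),\quad(0,-1),\quad(-1,0),\quad(-1,1),\quad(1,-1),\quad(-1,-1).
$$
Weyl's formula $\chi(\Ll_{(a,b)})=(a+1)(b+1)(a+b+2)/2$ gives
$$
(g_{ij})=\begin{pmatrix}
1&0&0&0&0&0\\
3&1&0&0&3&0\\
3&0&1&3&0&0\\
0&-1&0&1&-3&0\\
0&0&-1&-3&1&0\\
8&3&3&6&6&1
\end{pmatrix}.
$$
The fourth and the fifth line bundles have extensions in both directions, so no reordering makes the sequence exceptional. All leading principal minors are nevertheless equal to $1$.

Let now $\bG={\bf Sp}_4$, and let $X$ be the lagrangian grassmannian, a three-dimensional quadric, with tautological bundle $\Uu$. In the standard coordinates $\Lambda_I=\{(a,b)\in\Zz^2\colon a\geq b\}$ and $\Uu^{(a,b)}={\sf S}^{a-b}\Uu^{\vee}(b)$. For $c=-(2\varepsilon,\varepsilon)$ the surviving weights are $(0,0)$, $(0,-1)$, $(-1,-1)$, $(1,-1)$. The corresponding bundles are
$$
\Oo_X,\qquad\Uu,\qquad\Oo_X(-1),\qquad{\sf S}^{2}\Uu^{\vee}(-1)={\mathcal T}_X(-1).
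$$
The last one is not exceptional (\cite{KP}, Section 1.3). The trivial bundle of rank five has a filtration with factors $\Oo_X(-1)$, ${\mathcal T}_X(-1)$ and $\Oo_X(1)$. Hence the mutation of ${\mathcal T}_X(-1)$ through its predecessors is $\Oo_X(1)[-1]$.

On the same quadric take $c=(-5/2,7/2)$, which violates the inequalities of Theorem \ref{th:convex}, and let $K$ be the disc $x^2+y^2\leq45/2$. Then $\Lambda_I\cap(c+K)$ consists of the weights of $\Oo_X(-1),\dots,\Oo_X(2)$. The Gram matrix of these four line bundles has determinant $16$. So their classes span a subgroup of index $4$ in ${\rm K}^{0}(X)\simeq\Zz^4$. This subgroup is not a direct summand, and the subcategory generated by the four bundles is not admissible.

\end{document}
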